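# On the missing curvatures of Apollonian packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a bounded primitive integral Apollonian circle packing, at most $O(N^{38/39})$ admissible integers up to $N$ fail to be curvatures. Moreover, almost all admissible integers in every interval $[N,N+N^{8/9+\varepsilon}]$ are curvatures. These exponents do not depend on the size of the spectral gap of the Apollonian group.

## 1. Introduction

This note gives a numerical exponent in the Bourgain–Kontorovich theorem on Apollonian curvatures, and a version of that theorem for short intervals.

Fix a bounded primitive integral Apollonian packing. An integer is *admissible* if it is congruent modulo 24 to a curvature. Let $\mathcal E$ be the set of admissible positive integers which are not curvatures. Let $\delta=1.30568\ldots$ be the dimension of the residual set, and put
$$\eta_0=\frac{\delta-1}{12\delta-4}=0.0261\ldots$$

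**Theorem 1.** *Let $\eta<\eta_0$ and $\varepsilon>0$. For $N^{8/9+\varepsilon}\le H\le N$,*
$$|\mathcal E\cap[N,N+H]|\ll H\,(H^9/N^8)^{-\eta}.$$
*In particular, $|\mathcal E\cap[1,N]|\ll N^{38/39}$.*

Implied constants depend on the packing, $\eta$ and $\varepsilon$. The last assertion follows by dyadic summation, since Boyd's bound $\delta>1.3$ [B] gives $\eta_0>1/39$.

**Remark 1.** The local-global conjecture of [G-L-M-W-Y] and [F-S] asserted that $\mathcal E$ is finite. Bourgain and Fuchs [B-F] showed that the curvatures have positive density. Bourgain and Kontorovich [B-K] then obtained $|\mathcal E\cap[1,N]|\ll N^{1-\eta}$ for an unspecified $\eta>0$, which depends on a spectral gap; see [F-S-Z] for other packings. We know of no numerical value in the literature.

Haag, Kertzer, Rickards and Stange [H-K-R-S] disproved the conjecture: for many packings $|\mathcal E\cap[1,N]|\gg N^{1/2}$. Their corrected conjecture predicts the upper bound $O(N^{1/2})$, which Theorem 1 does not reach.

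**Remark 2.** Like [B-F] and [B-K], we use Sarnak's shifted quadratic forms [S]. The curvatures $v=(a,b,c,d)$ of four mutually tangent circles satisfy
$$\mathcal D(v):=2\sum v_i^2-\Big(\sum v_i\Big)^2=0.$$
The Apollonian group $\mathcal A$ is generated by the involutions $s_1,\dots,s_4$, where $s_i$ replaces $v_i$ by $2\sum_{j\ne i}v_j-v_i$. The circles tangent to the first circle have the curvatures $f_v(x,y)-a$ with $(x,y)=1$, where
$$f_v(x,y)=(a+b)x^2+(a+b+c-d)xy+(a+c)y^2 .$$

This form has discriminant $-4a^2$ and is primitive. Indeed, an odd prime dividing $a+b,a+c,a+d$ would divide $v$, and $\mathcal D(v)=0$ has no solution with all entries odd.

Suppose $a>0$. Since $\mathbb Z[i]$ has class number one, the correspondence between forms and ideals [C, §7] gives a lattice $\Lambda_v=\mathbb Zz_1+\mathbb Zz_2$ of index $a$ in $\mathbb Z[i]=\mathbb Z^2$ with $f_v(x,y)=|xz_1+yz_2|^2$ (compare [St]). Thus
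$$|z|^2-a\ \text{ is a curvature whenever } z\in\Lambda_v \text{ is primitive in }\mathbb Z^2. \tag{1.1}$$

It suffices to treat one admissible class modulo 24. Choose a curvature $b_*$ in this class. A primitive form properly represents an integer prime to 6, so the packing has a quadruple $v_*=(a_*,b_*,c_*,d_*)$ with $(a_*+b_*,6)=1$. Let $\mathcal O=\mathcal Av_*$, and let $\mathcal O_q$ be its reduction modulo $q$.

Fix $\kappa\in[0.3,\delta-1)$ with $\kappa/(8+12\kappa)>\eta$. For large $N$, set
$$T=(H^9/N^8)^{1/(8+12\kappa)},\qquad Z=T^\kappa,\qquad M=TZ\le H^{1/8}. \tag{1.2}$$
Note that $\log T\asymp\log N$. We write $X\lesssim Y$ if $X\ll_\epsilon N^{\epsilon}Y$ for every $\epsilon>0$.

**Proposition 2.** *There is a finitely supported random quadruple $v\in\mathcal O$, with first entry $1\le a\le T$, such that for some constant $0<c_1<1$:*

1. *$\mathbb P(\Lambda_v=\Lambda)\ll T^{-1-\kappa}$ for every lattice $\Lambda$;*
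2. *$\mathbb P(a\equiv t \bmod q)\ll q^{-\kappa/4}$ for all $t$ and all $q\le T^2$;*
3. *for every $q$, the law of $v \bmod q$ is at $\ell^1$-distance $O(q^2T^{-c_1})$ from the uniform law on $\mathcal O_q$.*

There are $\lesssim T$ lattices of a given index $a_0\le T$, so
$$\mathbb P(a=a_0)\lesssim Z^{-1}. \tag{1.3}$$

Let $w_v=a\prod_{p\mid a}(1-p^{-1})^{-1}\prod_{p\nmid a}(1-p^{-2})^{-1}$, so that $w_v\lesssim a$, and define
$$R(n)=\mathbb E\,w_v\,\big|\{z\in\Lambda_v \text{ primitive in }\mathbb Z^2:\ |z|^2=n+a\}\big|.$$

To describe the expected size of $R(n)$, let $\xi$ be a random point of $\prod_p\mathbb Z_p^2$ with independent components. The $p$-component is uniform on $\{\xi\not\equiv0 \bmod p\}$ if $p\nmid a$, and on $\{f_v(\xi)\not\equiv0 \bmod p\}$ if $p\mid a$. For $\alpha\in\mathbb Q/\mathbb Z$, let $\gamma_v(\alpha)$ be the mean of $e(\alpha(f_v(\xi)-a))$. With $\sum^*$ denoting a sum over reduced residues, put
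$$A_v(q,n)=\sum_{r \bmod q}^*\gamma_v(r/q)\,e(-rn/q),\qquad \mathfrak S(n)=\sum_{q\le M}\mathbb EA_v(q,n).$$

**Proposition 3.** *With $\lesssim H/Z$ exceptions, every $n\in[N,N+H]$ with $n\equiv b_* \bmod 24$ satisfies $\mathfrak S(n)\ge1/\log N$.*

**Proposition 4.** *With $\lesssim H/Z$ exceptions, every $n\in[N,N+H]$ satisfies $|R(n)-\pi\mathfrak S(n)|\le1/\log N$.*

Outside the two exceptional sets we have $R(n)>0$, so $n$ is a curvature by (1.1). Theorem 1 now follows from (1.2) and the choice of $\kappa$.

**Remark 3.** The proof of Proposition 4 follows the scheme of [B-K]: the circle method is applied to a family of shifted forms, and Poisson summation leads to Kloosterman sums.

The main new point is Proposition 3. The spectral gap controls the terms of $\mathfrak S$ only up to an unspecified power of $N$. For moduli of a larger size $Q$, we use the elementary bound in Proposition 2(2) inside a moment of order about $\log H/\log Q$. A smaller $Q$ allows a higher moment, and the total saving is a fixed power of $H$, whatever $c_1$ may be. Related moment computations for sums over fractions occur in [M-V] and [B-M].

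## 2. Proof of Proposition 2

We quote two facts.

* The number of $g\in\mathcal A$ with operator norm $\|g\|\le B$ is $\gg B^\delta$ ([L-P]; see [K-O]).
* The Cayley graphs of the reductions of $\mathcal A$ modulo $q$, with generators $s_1,\dots,s_4$, form an expander family as $q$ runs over all positive integers. This is Varjú's appendix to [B-K], where it is formulated for the spin cover.

**Lemma 1.** *An affine hyperplane contains $O_\epsilon(X^{1+\epsilon})$ points $v\in\mathbb Z^4$ with $\mathcal D(v)=0$ and $|v|\le X$, uniformly in the hyperplane.*

*Proof.* Slice the hyperplane by fixing $\sum v_i$. If this sum is already constant on it, fix $v_1$ instead. We get $O(X)$ planes, and in each the points lie on a circle $|v|^2=\text{const}$.

If such a circle contains three of the points, the integer points of its plane form a translate of a lattice with a basis of size $O(X)$. Completing squares gives an equation $x^2+Dy^2=m$ with $1\le D,m\le X^{O(1)}$. It has $O_\epsilon(X^\epsilon)$ solutions. ∎

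We read words in the $s_i$ in the order in which the letters are applied. Call a vector *$j$-dominant* if its entries are positive and the $j$-th exceeds the sum of the others. For $i\ne j$, the map $s_i$ takes a $j$-dominant vector to an $i$-dominant one. The largest entry increases, by a factor at most 6.

Let $\nu(g)$ be the sum of the coordinates of $g(1,1,1,1)$. By the preceding observation, $\nu$ increases along reduced words. Also $\nu(g)\asymp\|g\|$, because $\mathcal D/2$ is the standard Lorentz form in an orthonormal basis with time vector $\frac12(1,1,1,1)$.

Consider the reduced words along which $\nu$ first exceeds $B_0$ at the last letter. None is an initial segment of another. Their number is at least $|\{g:\nu(g)\le B_0\}|\gg B_0^\delta$. Keep a quarter of them having a common first letter $s_i$. Extend each by a bounded number of letters, keeping it reduced, so that it contains all four letters and does not end in $s_i$.

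Fix $\kappa<\kappa'<\delta-1$ and take $B_0$ to be a large constant. We obtain a finite set $\mathcal B$ of words and a constant $B$ with
$$\|g\|\le B\quad(g\in\mathcal B),\qquad |\mathcal B|\ge B^{1+\kappa'}.$$
Concatenations of these words are reduced and factor uniquely.

Choose a $j$-dominant $v_0\in\mathcal O$ with $j\ne i$. For this, take a circle inscribed between three circles of positive curvature, and apply one more generator if necessary. Distinct concatenations send $v_0$ to distinct vectors, since the word is recovered by repeatedly reflecting the largest entry.

Let $g_1,\dots,g_m$ be independent and uniform in $\mathcal B$. Let $h$ be an independent product of $L=\lfloor\epsilon_1m\rfloor$ independent uniform elements of $\{1,s_1,\dots,s_4\}$, where $\epsilon_1>0$ is a small constant. Take $m$ maximal with $6^LB^m|v_0|\le T$, and set
$$v=h\,g_m\cdots g_1v_0 .$$
Since $L\asymp\log T$, expansion gives (3).

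The reduced word for $hg_m\cdots g_1$ consists of a long initial segment of the word $g_m\cdots g_1$, followed by at most $L$ letters. Hence the entries of $v$ lie in $[1,T]$. Each generator occurs among the last $L+O(1)$ letters, so any two entries have ratio $O(6^L)$.

A quadruple with $\Lambda_v=\Lambda$ is therefore determined by a basis of $\Lambda$ whose vectors have squared length $O(6^La)$. A lattice of covolume $a$ has $O(6^L)$ primitive vectors of this size. Thus
$$\mathbb P(\Lambda_v=\Lambda)\ll6^{2L}|\mathcal B|^{-m}\ll T^{-1-\kappa}$$
if $\epsilon_1$ is small enough. This is (1).

For (2) we may assume that $q$ is large. Choose $m_1$ maximal such that $X=B^{m_1}|v_0|$ satisfies $(2X)^4<q$. Then $X\asymp q^{1/4}$, and $m_1\le m$ because $q\le T^2$.

Condition on $h$ and on $g_{m_1+1},\dots,g_m$. Now $a=u\cdot y$, where $u$ is a fixed primitive vector and $y=g_{m_1}\cdots g_1v_0$. The differences of solutions of $u\cdot y\equiv t \bmod q$ lie in a lattice of index $q$. Any four differences have determinant smaller than $q$ in absolute value, hence zero. So the solutions lie in an affine hyperplane. By Lemma 1 their probability is
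$$\ll X^{1+\epsilon}|\mathcal B|^{-m_1}\ll X^{-\kappa}\ll q^{-\kappa/4}.\qquad∎$$

## 3. Proof of Proposition 3

Put $\tilde p=p$ for odd primes $p$, and $\tilde2=8$. Let $\sigma_{v,p}(n)$ be $\tilde p$ times the probability that $f_v(\xi)-a\equiv n \bmod\tilde p$. Let $\chi$ be the nontrivial character modulo 4.

**Lemma 2.** *The function $A_v(q,n)$ is multiplicative in $q$ and depends only on $v$ and $n$ modulo $q$. It vanishes unless $q/(q,8)$ is odd and squarefree, and $\sum_{q\mid\tilde p}A_v(q,n)=\sigma_{v,p}(n)$. For odd $p$, the function $A_v(p,\cdot)$ has mean zero, and*
$$|A_v(p,n)|\le2,\qquad |A_v(p,n)|\le 2/p\quad\text{if }p\nmid a(n+a). \tag{3.1}$$

*Proof.* For odd $p$ the gradient of $f_v$ is nonzero modulo $p$ on the support of $\xi$. By Hensel's lemma, $f_v(\xi)$ is uniformly distributed within each class modulo $p$.

The same holds modulo 8 for $p=2$. If $a$ is odd, $f_v$ is equivalent to $x^2+y^2$ over $\mathbb Z_2$, and one coordinate is odd. If $a$ is even, $f_v(\xi)$ is odd and its law is invariant under multiplication by odd squares. This gives the vanishing.

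Let $p$ be odd. If $p\nmid a$, counting the values of a nondegenerate binary form gives
$$\sigma_{v,p}(n)=\frac p{p+\chi(p)}\quad(p\nmid n+a),\qquad \sigma_{v,p}(n)=\frac{(1+\chi(p))p}{p+1}\quad(p\mid n+a). \tag{3.2}$$
If $p\mid a$, the form has rank one modulo $p$. Then $\sigma_{v,p}$ equals $2p/(p-1)$ on half of the nonzero classes and vanishes elsewhere. These formulas give (3.1). The remaining statements follow from the definitions and the Chinese remainder theorem. ∎

We begin with the moduli $q\le Q_0=T^{c_1/5}$. By Proposition 2(3), we may replace $\mathbb EA_v(q,n)$ by its average $\bar A(q,n)$ over $\mathcal O_q$, with total error $O(T^{-c_1/5})$.

Fuchs [F] proved that for $p\ge5$ the set $\mathcal O_p$ consists of all nonzero zeros of $\mathcal D$ modulo $p$. She also proved that
$$\mathcal O_{q_1p_1\cdots p_r}=\mathcal O_{q_1}\times\mathcal O_{p_1}\times\dots\times\mathcal O_{p_r}$$
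for $q_1\mid24$ and distinct primes $p_i\ge5$.

For $p\ge5$, let $\bar\sigma_p$ be the average of $\sigma_{v,p}$ over $\mathcal O_p$. It has mean 1, and by scaling $v$ it is constant on the nonzero classes. Of the $p^3+O(p^2)$ points of $\mathcal O_p$, exactly $p^2-1$ have $a=0$. By (3.2), $0<\bar\sigma_p(0)<p$ and $\bar\sigma_p(0)=1+O(1/p)$. Hence
$$\bar\sigma_p(n)>0,\qquad \bar\sigma_p(n)=1+O\big((p,n)/p^2\big).$$

Let $\bar\sigma_{24}$ be the average of $\sigma_{v,2}\sigma_{v,3}$ over $\mathcal O_{24}$. It is positive at $b_*$, as one sees from $v=v_*$ and $\xi=(1,0)$. For our $n$ it follows that
$$\sum_{q\ge1}\bar A(q,n)=\bar\sigma_{24}(b_*)\prod_{p\ge5}\bar\sigma_p(n)\gg(\log\log N)^{-O(1)}.$$
The terms with $q>Q_0$ contribute $\lesssim1/Q_0$. Consequently
$$\sum_{q\le Q_0}\mathbb EA_v(q,n)\ge2/\log N. \tag{3.3}$$

The remaining moduli are split into the dyadic sums
$$W_Q(n)=\sum_{Q<q\le\min(2Q,M)}\mathbb EA_v(q,n),\qquad Q_0\le Q\le M .$$
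These are real periodic functions of $n$. Write $\langle\cdot\rangle$ for the mean over a period.

**Lemma 3.** *For each fixed even $k$, we have $\langle W_Q^k\rangle\lesssim Q^{-\kappa k/8}$.*

*Proof.* Put $\omega=\kappa/4$. Take independent copies $v_1,\dots,v_k$ of $v$, with first entries $a_1,\dots,a_k$. Then
$$\langle W_Q^k\rangle=\mathbb E\sum_{q_1,\dots,q_k}\Big\langle\prod_iA_{v_i}(q_i,\cdot)\Big\rangle .$$
The mean factors over primes, and the prime 2 contributes $O(1)$. For an odd prime $p$, let $I=\{i:p\mid q_i\}$. The factor at $p$ vanishes if $|I|=1$.

For $|I|\ge2$, put $I_0=\{i\in I:p\mid a_i\}$. There are two cases.

* *First kind: $I_0=I$.* The factor is $O(1)$. Put $C=\emptyset$, call $\min I$ the leader, and let $J=I\setminus\{\min I\}$.
* *Second kind: $I_0\ne I$.* Partition $I\setminus I_0$ according to $a_i \bmod p$, and let $C$ be a largest class. Call $\min C$ the leader, and let $J=(I_0\cup C)\setminus\{\min C\}$. By (3.1) the factor is $O(p^{-1-e})$, where $e=|I\setminus(I_0\cup C)|$.

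Set $e=0$ for the first kind. In both cases $|J|+e=|I|-1$. For each $i\in J$, the triple $\tau=(I,I_0,C)$ prescribes $a_i \bmod p$, either as zero or as $a_l$ for a specified $l<i$.

Let $d_\tau$ be the product of the primes of type $\tau$. These numbers are pairwise coprime and determine the odd parts of the $q_i$. Since $q_i>Q$ and $|I|/2\le|I|-1$,
$$Q^{\omega k/2}\ll\prod_\tau d_\tau^{\omega(|J_\tau|+e_\tau)} .$$
Put $D_i=\prod_{\tau:\,i\in J_\tau}d_\tau$, so that $D_i\le M$. As $\omega\le1$, we obtain
$$Q^{\omega k/2}\langle W_Q^k\rangle\lesssim\mathbb E\sum_{(d_\tau)}\ \prod_{\tau\text{ of second kind}}d_\tau^{-1}\ \prod_{i=1}^kD_i^{\omega}\,\mathbf 1_{\mathcal C_i}. \tag{3.4}$$
Here all $d_\tau\le M$, and $\mathcal C_i$ is the following set of conditions:

* $D_i\le M$, and its factors $d_\tau$ are pairwise coprime;
* $a_i$ lies in the class modulo $D_i$ prescribed by the types and by $a_1,\dots,a_{i-1}$;
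* $d_\tau\mid a_i$ for every $\tau$ of the first kind with leader $i$.

Fix the $d_\tau$ of the second kind, and treat $i=k,k-1,\dots,1$ in turn. At step $i$, first sum over the $d_\tau$ of the first kind with leader $i$. They do not occur in $D_1,\dots,D_i$, and by the divisor bound there are $\lesssim1$ choices. Then take the expectation over $v_i$. By Proposition 2(2) this cancels the factor $D_i^\omega$.

After the $k$ steps, only a bounded number of sums $\sum_{d\le M}1/d$ remain. So the right side of (3.4) is $\lesssim1$. ∎

Let $k$ be the largest even integer with $Q^k\le H$. It is bounded because $Q\ge Q_0$, and $Q^k>H^{3/4}$ by (1.2).

The function $W_Q^{k/2}$ is a linear combination of exponentials $e(n\alpha)$, where $\alpha$ has denominator at most $(2Q)^{k/2}$. The large sieve inequality and Lemma 3 give
$$\sum_{N\le n\le N+H}W_Q(n)^k\ll\big(H+(2Q)^k\big)\langle W_Q^k\rangle\lesssim H^{1-3\kappa/32}\le H/Z .$$
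The last step uses $8+12\kappa>32/3$.

Thus, with $\lesssim H/Z$ exceptions, $|W_Q(n)|\le(\log N)^{-3}$ for all the dyadic $Q$. Together with (3.3), this gives Proposition 3. ∎

## 4. Proof of Proposition 4

Fix a smooth $\psi\ge0$ supported in $[-\frac12,2]$, with $\psi\ge1$ on $[0,1]$. Put $\Psi(t)=\psi((t-N)/H)$.

We first truncate the primitivity condition. Let
$$\Lambda_v^\flat=\{z\in\Lambda_v:(|z|^2,a)=1\}.$$
For $p\mid a$, the image of $\Lambda_v$ in $\mathbb Z^2/p\mathbb Z^2$ is a line on which the norm is not identically zero, since $f_v$ is primitive. So $\Lambda_v^\flat$ consists of the $z\in\Lambda_v$ which are divisible in $\mathbb Z^2$ by no prime $p\mid a$. Comparing indices shows that
$$\Lambda_v=\mathbb Zz+a\mathbb Z^2\qquad\text{for every }z\in\Lambda_v^\flat. \tag{4.1}$$

Define
$$F_v=w_v\sum_{\ell\le Z,\ (\ell,a)=1}\mu(\ell)\mathbf 1_{\ell\Lambda_v^\flat},\qquad R_Z(n)=\mathbb E\sum_{|z|^2=n+a}F_v(z).$$
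Without the restriction $\ell\le Z$, this would be $R(n)$.

The lattice $\ell\Lambda_v$ is a union of $a$ cosets of $\ell a\mathbb Z^2$. It therefore has $O(H/(a\ell^2)+\sqrt N/\ell+a)$ points with $\Psi(|z|^2-a)\ne0$, and it has none unless $\ell\ll\sqrt N$. Hence
$$\sum_n\Psi(n)|R(n)-R_Z(n)|\lesssim H/Z+T^2\sqrt N\ll H/Z, \tag{4.2}$$
$$\sum_z\Psi(|z|^2-a)|F_v(z)|\lesssim H. \tag{4.3}$$
By (4.2) and Chebyshev's inequality, it is enough to show that
$$\sum_n\Psi(n)^2|R_Z(n)-\pi\mathfrak S(n)|^2\lesssim H/Z. \tag{4.4}$$

Let $\gamma_{v,Z}(\alpha)$ be the mean value of $F_v(z)e(\alpha(|z|^2-a))$ over $\mathbb Z^2$. Below, $\sum_{q,r}$ runs over $q\le\sqrt H$ and reduced residues $r \bmod q$.

**Lemma 4.** *We have*
$$\sum_{q,r}|\gamma_{v,Z}(r/q)|^2\lesssim1,\qquad \sum_{q,r}|(\gamma_{v,Z}-\gamma_v)(r/q)|^2\lesssim Z^{-1}, \tag{4.5}$$
$$\sum_{q,r:\ q>M}|\mathbb E\gamma_v(r/q)|^2\lesssim Z^{-1}. \tag{4.6}$$

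*Proof.* Let $\phi(\alpha)$ be the mean of $e(\alpha|z|^2)$ over $\Lambda_v^\flat$. Then
$$\gamma_{v,Z}(\alpha)=e(-a\alpha)\prod_{p\nmid a}(1-p^{-2})^{-1}\sum_{\ell\le Z,\ (\ell,a)=1}\frac{\mu(\ell)}{\ell^2}\,\phi(\ell^2\alpha),$$
and $\gamma_v$ is the same expression summed over all $\ell$ prime to $a$.

Split $q=q'q''$, where $q'\mid a^\infty$ and $(q'',a)=1$. The function $\phi$ factors accordingly. By Lemma 2 and Parseval, the sum of $|\phi|^2$ over all fractions with denominator dividing $a^\infty$ is $\prod_{p\mid a}\langle\sigma_{v,p}^2\rangle\lesssim1$. The other factor is an ordinary Gauss sum, so $|\phi(\ell^2r/q'')|\le2(q'',\ell^2)/q''$. Therefore
$$\sum_{q,r}|\phi(\ell^2r/q)\,\phi(\ell'^2r/q)|\lesssim\sum_{q\le\sqrt H}\frac{(q,\ell^2)(q,\ell'^2)}q\ll_\epsilon(\ell\ell')^\epsilon(\ell,\ell')^2\log N .$$
Multiply by $(\ell\ell')^{-2}$, and sum over all $\ell,\ell'$ or over $\ell,\ell'>Z$. This gives (4.5).

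For (4.6), let $v'$ be an independent copy of $v$, with first entry $a'$. Then
$$\sum_r^*|\mathbb E\gamma_v(r/q)|^2=\mathbb E\,\langle A_v(q,\cdot)A_{v'}(q,\cdot)\rangle .$$
By (3.1), the factor at $p$ is always $O(1)$. It is $O(1/p)$ if $p\nmid(a,a')$, and $O(1/p^2)$ if $p\nmid aa'(a-a')$. For $a\ne a'$, the sum over $q>M$ is thus
$$\lesssim T\sum_{q>M}\frac{(q,aa'(a-a'))}{q^2}\lesssim \frac TM=\frac1Z .$$
For $a=a'$ it is $\lesssim\sum_{q\le\sqrt H}(q,a)/q\lesssim1$, and this event has probability $\lesssim1/Z$ by (1.3). ∎

Set
$$S_v(\theta)=\sum_zF_v(z)\Psi(|z|^2-a)\,e\big(\theta(|z|^2-a)\big),$$
and expand $F_v(z)=\sum_\lambda c_v(\lambda)e(\lambda\cdot z)$ with $\lambda\in[0,1)^2$.

By inclusion–exclusion over the primes dividing $a$, the function $F_v/w_v$ is a signed sum of $\lesssim Z$ indicators of lattices. Each indicator has Fourier coefficients forming the uniform probability measure on a finite subgroup of $\mathbb R^2/\mathbb Z^2$. In a finite subgroup of $\mathbb R/\mathbb Z$, the proportion of elements with $0<\|x\|\le\rho$ is at most $2\rho$. Applying this to the coordinates of $q\lambda$, we get, for all $q$ and $\rho>0$,
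$$\sum_\lambda|c_v(\lambda)|\cdot\big|\{u\in\mathbb Z^2:0<|u-q\lambda|\le\rho\}\big|\lesssim TZ\rho(1+\rho). \tag{4.7}$$

Poisson summation gives
$$S_v(r/q+\beta)=e(-ar/q)\sum_\lambda c_v(\lambda)\sum_{u\in\mathbb Z^2}G(q,r,u)\,J_v(\beta,u/q-\lambda), \tag{4.8}$$
where
$$G(q,r,u)=\frac1{q^2}\sum_{z \bmod q}e\Big(\frac{r|z|^2+u\cdot z}q\Big),$$
$$J_v(\beta,y)=\int_{\mathbb R^2}\Psi(|x|^2-a)\,e\big(\beta(|x|^2-a)-y\cdot x\big)\,dx .$$
The terms with $u=q\lambda$ add up to $\gamma_{v,Z}(r/q)J(\beta)$, where $J(\beta)=\pi\int\Psi(t)e(\beta t)\,dt$. Denote the sum of the other terms by $\Delta_v(q,r,\beta)$.

**Lemma 5.**
$$\sum_{q,r}\int_{|\beta|\le1/(q\sqrt H)}|\mathbb E\Delta_v(q,r,\beta)|^2\,d\beta\lesssim H/Z .$$

*Proof.* Expand the square using an independent copy $v'$. We first take the terms with $a\ne a'$.

Put $K=1+H|\beta|$. We claim that $|J_v(\beta,y)|\ll H/K$. The bound $O(H)$ is trivial. The integral of $e(\beta|x|^2-y\cdot x)$ over any disc is $O(1/|\beta|)$, as one sees in polar coordinates about $y/(2\beta)$. The weight $\Psi(|x|^2-a)$ is a superposition of indicators of discs with total mass $O(1)$, and the claim follows.

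Integration by parts shows that the terms of (4.8) with $|u/q-\lambda|>N^\epsilon K\sqrt N/H$ are negligible. Since $qK\le2\sqrt H$, (4.7) gives
$$\sum_\lambda|c_v(\lambda)|\sum_{u\ne q\lambda}|J_v(\beta,u/q-\lambda)|\lesssim\frac HK\cdot TZ\cdot\frac{qK\sqrt N}H\sqrt{\frac NH}=\frac{TZqN}{\sqrt H}. \tag{4.9}$$

For odd $q$ we have $G(q,r,u)=\chi(q)q^{-1}e(-\overline{4r}\,|u|^2/q)$, and $|G|\le2/q$ for all $q$. Write $q=2^jq'$ with $q'$ odd. Use Weil's bound for the Kloosterman sum modulo $q'$, and the trivial bound modulo $2^j$. Uniformly in $u,u'$, this yields
$$\Big|\sum_r^*e\Big(\frac{(a'-a)r}q\Big)G(q,r,u)\overline{G(q,r,u')}\Big|\lesssim q^{-3/2}\,2^{j/2}(q',a-a')^{1/2}.$$
Combined with (4.9), this bounds the contribution of $a\ne a'$ by
$$\lesssim\frac{(TZN)^2}{H^{3/2}}\max_{0<t\le T}\sum_{q\le\sqrt H}q^{-1/2}\,2^{j/2}(q',t)^{1/2}\lesssim\frac{(TZN)^2}{H^{5/4}}=\frac HZ .$$
The final equality is the reason for the choice (1.2).

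Now take the terms with $a=a'$. The arcs overlap at most $O(\log N)$ times, and $\int|J|^2\ll H$. So these terms contribute
$$\lesssim\sum_{a_0}\int_0^1|\mathbb E\mathbf 1_{a=a_0}S_v(\theta)|^2d\theta+H\sum_{a_0}\sum_{q,r}|\mathbb E\mathbf 1_{a=a_0}\gamma_{v,Z}(r/q)|^2 .$$
The second term is $\lesssim H/Z$ by (1.3) and (4.5).

For the first, recall from (4.1) that $a_0$ and a point $z$ with $F_v(z)\ne0$ determine $\Lambda_v$. There are $\lesssim1$ points $z$ of a given norm $n+a_0\asymp N$. By Proposition 2(1),
$$\mathbb E\,\mathbf 1_{a=a_0}\sum_{|z|^2=n+a_0}|F_v(z)|\lesssim T\cdot T^{-1-\kappa}=1/Z .$$
Parseval and (4.3) now bound the first term by $\lesssim H/Z$. ∎

By Dirichlet's theorem, every $\theta$ can be written as $r/q+\beta$ with $q\le\sqrt H$ and $|\beta|\le1/(q\sqrt H)$. If $\theta$ is within $H^{-3/4}$ of a fraction with denominator at most $M$, choose that fraction. It is unique and allowed, because $M\le H^{1/8}$.

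The function $J(\beta)$ is negligible for $|\beta|>H^{-3/4}$. So, by Poisson summation and up to a negligible error,
$$\sum_n\Psi(n)\,\pi\mathfrak S(n)\,e(n\theta)=\mathbf 1_{q\le M}\,\mathbb E\gamma_v(r/q)\,J(\beta).$$
On the other hand,
$$\sum_n\Psi(n)R_Z(n)\,e(n\theta)=\mathbb E\gamma_{v,Z}(r/q)\,J(\beta)+\mathbb E\Delta_v(q,r,\beta).$$
By Parseval, the left side of (4.4) is therefore
$$\ll1+\sum_{q,r}\int_{|\beta|\le1/(q\sqrt H)}|\mathbb E\Delta_v|^2\,d\beta+H\sum_{q,r}|\mathbb E(\gamma_{v,Z}-\gamma_v)(r/q)|^2+H\sum_{q,r:\ q>M}|\mathbb E\gamma_v(r/q)|^2 .$$
Lemmas 4 and 5 show that this is $\lesssim H/Z$. Proposition 4 follows, and with it Theorem 1. ∎

## References

[B] D. W. Boyd, *Improved bounds for the disk-packing constant*, Aequationes Math. 9 (1973); *The residual set dimension of the Apollonian packing*, Mathematika 20 (1973).

[B-F] J. Bourgain, E. Fuchs, *A proof of the positive density conjecture for integer Apollonian circle packings*, J. Amer. Math. Soc. 24 (2011).

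[B-K] J. Bourgain, A. Kontorovich, *On the local-global conjecture for integral Apollonian gaskets*, with an appendix by P. Varjú, Invent. Math. 196 (2014).

[B-M] T. Bloom, J. Maynard, *A new upper bound for sets with no square differences*, Compos. Math. 158 (2022).

[C] D. Cox, *Primes of the form $x^2+ny^2$*, Wiley, 1989.

[F] E. Fuchs, *Strong approximation in the Apollonian group*, J. Number Theory 131 (2011).

[F-S] E. Fuchs, K. Sanden, *Some experiments with integral Apollonian circle packings*, Exp. Math. 20 (2011).

[F-S-Z] E. Fuchs, K. Stange, X. Zhang, *Local-global principles in circle packings*, Compos. Math. 155 (2019).

[G-L-M-W-Y] R. Graham, J. Lagarias, C. Mallows, A. Wilks, C. Yan, *Apollonian circle packings: number theory*, J. Number Theory 100 (2003).

[H-K-R-S] S. Haag, C. Kertzer, J. Rickards, K. Stange, *The local-global conjecture for Apollonian circle packings is false*, Ann. of Math. 200 (2024).

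[K-O] A. Kontorovich, H. Oh, *Apollonian circle packings and closed horospheres on hyperbolic 3-manifolds*, J. Amer. Math. Soc. 24 (2011).

[L-P] P. Lax, R. Phillips, *The asymptotic distribution of lattice points in Euclidean and non-Euclidean spaces*, J. Funct. Anal. 46 (1982).

[M-V] H. Montgomery, R. Vaughan, *On the distribution of reduced residues*, Ann. of Math. 123 (1986).

[S] P. Sarnak, *Letter to J. Lagarias about integral Apollonian packings*, 2007.

[St] K. Stange, *The Apollonian structure of Bianchi groups*, Trans. Amer. Math. Soc. 370 (2018).
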